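# Boyd's conjecture on the house of reciprocal algebraic integers, and a new constant in the Schinzel–Zassenhaus inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha\neq0$ be an algebraic integer of degree $n$ that is not a root of unity. Dimitrov proved that $\alpha$ has a conjugate of modulus at least $e^{c/n}$, with $c=0.1732\ldots$. Boyd conjectured in 1985 that the best constant is $c=0.4217\ldots$. We prove Boyd's bound for all reciprocal $\alpha$, with $c=0.423$. We also prove that $c=0.39$ is valid for all $\alpha$. The main analytic tool is a quantitative form of Dubinin's hedgehog theorem for spines of unequal lengths.

## 1. Introduction

Throughout, $\alpha\ne0$ is an algebraic integer of degree $n$ that is not a root of unity. Its conjugates are $\alpha_1,\dots,\alpha_n$ and its minimal polynomial is $P$. Put
$$\operatorname{house}(\alpha)=\max_i|\alpha_i|,\qquad M(\alpha)=\prod_i\max(1,|\alpha_i|).$$
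We call $\alpha$ *reciprocal* if $1/\alpha$ is a conjugate of $\alpha$.

Kronecker's theorem gives $\operatorname{house}(\alpha)>1$. Schinzel and Zassenhaus [SZ] conjectured that
$$n\log\operatorname{house}(\alpha)\ge c \tag{1}$$
for an absolute constant $c>0$. Let $\theta=1.3247\ldots$ be the real root of $x^3-x-1$. Boyd [B] conjectured that the best constant is
$$c_B=\tfrac32\log\theta=0.42179\ldots,$$
the value given by $x^{3k}+x^{2k}-1$. He also conjectured that, in each degree, the smallest house is attained only by nonreciprocal numbers.

### Previous results

- Dimitrov [Di] proved (1) with $c=\frac14\log2=0.1732\ldots$. To my knowledge this is the best constant known, both for all $\alpha$ and for all reciprocal $\alpha$.
- For reciprocal $\alpha$ with **no conjugate on the unit circle**, Dimitrov obtained $\frac12\log 2$. Pritsker [Pr] improved this to $\frac12\log(1+\sqrt2)=0.4406\ldots$, which proves Boyd's bound in that special case.
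- For nonreciprocal $\alpha$, Smyth's theorem $M(\alpha)\ge\theta$ [S1] gives $c=0.2811\ldots$. Dubickas [Dk] improved this to $0.3096\ldots$ for large $n$.
- Rhin and Wu [RW] verified Boyd's bound for $n\le28$.

### New results

**Theorem 1.** *If $\alpha$ is reciprocal, then*
$$\operatorname{house}(\alpha)>e^{0.423/n}>\theta^{3/(2n)}.$$

This settles the reciprocal case of Boyd's conjectured inequality, in every degree and with no restriction on the conjugates.

**Corollary 2.** *If $3\mid n$, then every $\alpha$ of smallest house in degree $n$ is nonreciprocal.*

**Theorem 3.** *For every $\alpha$ we have $\operatorname{house}(\alpha)>e^{0.39/n}$.*

The best constant in (1) therefore lies between $0.39$ and $0.4218$. I do not prove Boyd's sharp bound for nonreciprocal numbers. By Theorem 1 and Smyth's theorem, a counterexample would have to be a nonreciprocal unit with more than $2n/3$ conjugates outside the unit circle.

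### Method

For Theorem 1 we follow the Carlson–Pólya scheme used by Dimitrov, and by Delaygue [De] in his work on Ruzsa's conjecture. Congruences bound nonzero Hankel determinants from below. The logarithmic capacity of a *hedgehog* $K=\bigcup_{j=1}^N[0,\omega_j]$ bounds them from above. Both authors estimate this capacity by Dubinin's theorem [Db]:
$$\operatorname{cap}K\le4^{-1/N}\max_j|\omega_j|.$$
That estimate uses only the longest spine. We replace it with the following one.

**Theorem 4.** *Let $\omega_1,\dots,\omega_N\in\mathbb C\setminus\{0\}$, let $K=\bigcup_j[0,\omega_j]$, and put $\kappa=0.48$. There are $\mu_1,\dots,\mu_N\ge0$ with sum $1$ such that*
$$\log\operatorname{cap}K\le\sum_j\mu_j\log|\omega_j|-\kappa\sum_j\mu_j^2-\frac{\log4-\kappa}{N}.\tag{2}$$

Since $\sum\mu_j^2\ge1/N$, this contains Dubinin's inequality. The quadratic term penalises weights that concentrate on the long spines. The proof is a length–area argument and uses no symmetrisation.

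For nonreciprocal $\alpha$ we use integer determinants attached to a Toeplitz matrix of size $n$. That argument builds on Smyth's use of Blaschke products [S1], the Schur–Cohn form, and Smyth's method of auxiliary functions [S2].

## 2. Proof of Theorem 4

If several $\omega_j$ lie on one ray, keep one of largest modulus and give the others weight zero. This is permitted because (2) becomes weaker as $N$ increases. So assume that the $N$ rays are distinct.

### Step 1. The weights

Let $\mathbb D$ be the unit disc. Let $f$ map $\mathbb D$ conformally onto $\widehat{\mathbb C}\setminus K$, with $f(0)=\infty$. The Schwarz–Christoffel formula for radial slits gives
$$f(z)=\frac Cz\prod_{i=1}^N(1-z/a_i)^{2\lambda_i},\qquad |C|=\operatorname{cap}K.$$
Here the $a_i$ are distinct points of the unit circle, and the $2\pi\lambda_i>0$ are the angles between consecutive spines. Thus $\sum\lambda_i=1$ and
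$$q(z):=-\frac{zf'(z)}{f(z)}=\sum_i\lambda_i\frac{a_i+z}{a_i-z}.$$

The rational function $q$ has positive real part in $\mathbb D$ and is purely imaginary on the circle. Its $N$ zeros $b_j$ lie on the circle and interlace with the $a_i$. They are the preimages of the tips, so we may number them so that $f(b_j)=\omega_j$.

The function $p=1/q$ also has positive real part in $\mathbb D$ and is purely imaginary on the circle, and $p(0)=1$. Hence
$$p(z)=\sum_j\mu_j\frac{b_j+z}{b_j-z},\qquad \mu_j>0,\quad\sum_j\mu_j=1.$$
These are our weights. Define
$$E:=\sum_j\mu_j\log|\omega_j|-\log\operatorname{cap}K=2\sum_{i,j}\lambda_i\mu_j\log|1-\bar a_ib_j|$$
and $V:=\sum_j\mu_j^2-1/N\ge0$. We must show that
$$E\ge\frac{\log4}{N}+\kappa V.\tag{3}$$

### Step 2. An area formula for $E$

Write $q=1+2\sum_{k\ge1}q_kz^k$ and $p=1+2\sum_{k\ge1}p_kz^k$, where $q_k=\sum_i\lambda_i\bar a_i^k$ and $p_k=\sum_j\mu_j\bar b_j^k$. We have
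$$\operatorname{Re}(q\bar p)=\operatorname{Re}(\bar p/p)=1-2\sin^2(\arg p).$$
So the mean of $\sin^2(\arg p)$ on the circle $|z|=t<1$ equals $-2\operatorname{Re}\sum_kq_k\bar p_kt^{2k}$. Integrating against $2\,dt/t$ gives, for $\rho<1$,
$$\frac1\pi\int_{|z|<\rho}\sin^2(\arg p)\,\frac{dA}{|z|^2}=2\sum_{i,j}\lambda_i\mu_j\log|1-\rho^2\bar a_ib_j|.\tag{4}$$

On the strip $\Sigma=\{\zeta=\tau+i\xi:|\xi|<\pi/2\}$ and its closure, define
$$G(\zeta)=\sin^2\xi+\tfrac23(\cosh\tau\cos\xi-1).$$
Then $G\ge(1-\cos\xi)(\frac13+\cos\xi)\ge0$, and $G>0$ when $\tau\ne0$. Moreover,
$$G(\log p)-\sin^2(\arg p)=\tfrac13\operatorname{Re}(p+q-2),$$
and the right side has mean zero on every circle $|z|=t<1$. We may therefore replace $\sin^2(\arg p)$ by $G(\log p)$ in (4). Letting $\rho\to1$ gives
$$E=\frac1\pi\int_{\mathbb D}G(\log p(z))\,\frac{dA}{|z|^2}.\tag{5}$$

### Step 3. Changing variables

The map $\log p:\mathbb D\to\Sigma$ is a branched covering of degree $N$. Away from $\zeta=0$ and the finitely many critical values, let $z_1(\zeta),\dots,z_N(\zeta)$ be its local inverses, and put $Z_j=z_j'/z_j$. Then (5) becomes
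$$E=\frac1\pi\iint_\Sigma G\sum_j|Z_j|^2\,d\tau\,d\xi.\tag{6}$$

The $z_j(\zeta)$ are the roots of the polynomial $(p(z)-e^\zeta)\prod_j(b_j-z)$. Since $p(0)=1$ and $p(\infty)=-1$, their product is
$$\prod_jz_j(\zeta)=\frac{e^\zeta-1}{e^\zeta+1}\prod_jb_j.$$
Logarithmic differentiation gives
$$\sum_jZ_j=\frac1{\sinh\zeta}.\tag{7}$$

For a single spine we have $b_1=-a_1$, so $E=\log4$. In that case (6) and (7) give
$$\frac1\pi\iint_\Sigma\frac{G}{|\sinh\zeta|^2}\,d\tau\,d\xi=\log4.$$

For general $N$, put $W_j=Z_j-1/(N\sinh\zeta)$. By (7), $\sum_j W_j=0$. Hence (6) yields the identity
$$E=\frac{\log4}N+\frac1\pi\iint_\Sigma G\sum_j|W_j|^2\,d\tau\,d\xi.\tag{8}$$
This already proves Dubinin's inequality. It remains to bound the last term below by $\kappa V$.

### Step 4. A length–area estimate

Fix $\tau>0$ that is not the real part of a critical value. The function $p$ has no critical points on the unit circle. So the set $\{z\in\overline{\mathbb D}:|p(z)|=e^\tau\}$ consists of $N$ disjoint simple cross-cuts
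$$\Gamma_j:\quad \xi\mapsto z_j(\tau+i\xi),\qquad|\xi|\le\pi/2.$$
None of them contains $0$ or any $b_i$. Put
$$\Delta_j=\frac1{2\pi}\operatorname{Im}\int_{\Gamma_j}p(z)\frac{dz}z=\frac1{2\pi}\operatorname{Re}\int_{-\pi/2}^{\pi/2}e^\zeta Z_j\,d\xi.$$
For $\tau>0$ we have $e^\zeta/\sinh\zeta=2\sum_{k\ge0}e^{-2k\zeta}$, whose integral over $|\xi|\le\pi/2$ is $2\pi$. Therefore
$$\sum_j\Delta_j=1,\qquad \Delta_j-\frac1N=\frac1{2\pi}\operatorname{Re}\int_{-\pi/2}^{\pi/2}e^\zeta W_j\,d\xi.\tag{9}$$

**Claim.** $\sum_j\Delta_j^2\ge\sum_i\mu_i^2$.

*Proof.* Let $D_j$ be the component of $\mathbb D\setminus\Gamma_j$ that does not contain $0$. Let $I_j$ be the arc of the unit circle on its boundary. The differential $p\,dz/z$ is holomorphic in $D_j$, is real along the circle, and has residue $-2\mu_i$ at $b_i$. Apply Cauchy's theorem to $D_j$, with small indentations at the points $b_i\in I_j$, and take imaginary parts. This gives
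$$|\Delta_j|=\sum_{b_i\in I_j}\mu_i.$$

The cross-cuts are disjoint, so $\mathbb D\setminus\bigcup_j\overline{D_j}$ is the component of $\mathbb D\setminus\bigcup_j\Gamma_j$ containing $0$. On this component $|p|<e^\tau$, because $p(0)=1$. Hence no pole $b_i$ lies on its boundary, and every $b_i$ belongs to at least one $I_j$. As the $\mu_i$ are positive, squaring and summing over $j$ proves the claim. ∎

By the claim and (9), $\sum_j(\Delta_j-1/N)^2\ge V$. For $s=\cosh\tau$, set
$$J(s)=\int_{-\pi/2}^{\pi/2}\frac{d\xi}{G(\tau+i\xi)}=\int_{-\pi/2}^{\pi/2}\frac{d\xi}{\frac13+\frac23s\cos\xi-\cos^2\xi}.$$
The Cauchy–Schwarz inequality applied to (9) gives
$$4\pi^2V\le e^{2\tau}J(\cosh\tau)\int_{-\pi/2}^{\pi/2}G\sum_j|W_j|^2\,d\xi.$$
Insert this in (8) and discard the region $\tau<0$. We obtain
$$E\ge\frac{\log4}N+\kappa_0V,\qquad\text{where}\quad\kappa_0=4\pi\int_0^\infty\frac{e^{-2\tau}\,d\tau}{J(\cosh\tau)}.$$

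### Step 5. The bound $\kappa_0>0.48$

For $s>1$ put $R=\sqrt{s^2+3}$, $u=(R-s)/3$ and $v=(R+s)/3$. Then $0<u<1<v$ and $G=(u+\cos\xi)(v-\cos\xi)$. Partial fractions give
$$J(s)=\frac3R\left(\frac{\operatorname{arcosh}(1/u)}{\sqrt{1-u^2}}+\frac{\arccos(-1/v)}{\sqrt{v^2-1}}\right).\tag{10}$$

By Cauchy–Schwarz, $1/J(s)$ is the minimum of $\int G\phi^2\,d\xi$ over real functions $\phi$ with $\int\phi\,d\xi=1$. It is thus a minimum of increasing affine functions of $s$. So $1/J$ is positive, increasing and concave on $(1,\infty)$.

In the table below, $s_i=(\rho_i+\rho_i^{-1})/2$. The bounds for $J(s_i)$ come from (10), and they show that $k_i\le1/J(s_i)$ for $i\ge1$. The last column gives lower bounds for
$$t_i=\frac{k_i-k_{i-1}}{s_i-s_{i-1}}\int_{\rho_i}^{\rho_{i-1}}(1-\rho^2)\,d\rho.$$

| $i$ | $\rho_i$ | $s_i$ | $J(s_i)<$ | $k_i$ | $t_i>$ |
|---|---|---|---|---|---|
| 0 | 1 | 1 | | 0 | |
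| 1 | 0.9 | 181/180 | 64.4 | 0.0155 | 0.0269 |
| 2 | 0.8 | 1.025 | 30.82 | 0.0324 | 0.0240 |
| 3 | 0.6 | 17/15 | 13.58 | 0.0736 | 0.0385 |
| 4 | 0.4 | 1.45 | 7.34 | 0.136 | 0.0294 |
| 5 | 0.2 | 2.6 | 3.63 | 0.275 | 0.0219 |
| 6 | 0.1 | 5.05 | 2.03 | 0.492 | 0.0086 |
| 7 | 0.02 | 25.01 | 0.564 | 1.77 | 0.0050 |

Let $\ell$ be the piecewise linear function through the points $(s_i,k_i)$, continued as a constant beyond $s_7$. Concavity and monotonicity give $1/J\ge\ell$. Integrating by parts and substituting $\rho=e^{-\tau}$, we find
$$\kappa_0\ge2\pi\int_0^\infty e^{-2\tau}\ell'(\cosh\tau)\sinh\tau\,d\tau=\pi\sum_{i=1}^7t_i>0.1543\,\pi>0.48.$$
This proves (3), and hence Theorem 4. ∎

## 3. Reciprocal algebraic integers

We use the following classical theorem [Po]. It follows from Kronecker's rationality criterion and Pólya's bound $\limsup_m|\det H_m|^{1/m^2}\le\operatorname{cap}K$ for the Hankel matrices $H_m$ of the series.

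**Pólya's theorem.** *Let $K\subset\mathbb C$ be compact, with connected complement and $\operatorname{cap}K<1$. A series in $\mathbb Z[[1/z]]$ that extends holomorphically to $\widehat{\mathbb C}\setminus K$ is rational.*

The next lemma is due to Dimitrov [Di]. We include a proof.

**Lemma 5.** *Suppose that $\alpha^2$ has degree $n$. Then the hedgehog*
$$K=\bigcup_i\big([0,\alpha_i^2]\cup[0,\alpha_i^4]\big)$$
*has capacity at least $1$.*

*Proof.* Put $P_m(z)=\prod_i(z-\alpha_i^m)$. Let $Q(z)=A(z^2)+zB(z^2)$ be any monic integer polynomial of degree $n$. The monic polynomial whose roots are the squares of those of $Q$ is $(-1)^n(A(z)^2-zB(z)^2)$. It is congruent to $Q$ modulo $2$, and its class modulo $4$ depends only on $Q$ modulo $2$. Hence $P_2\equiv P\pmod2$, and therefore $P_4\equiv P_2\pmod4$.

Thus $P_4/P_2=1+4Y$ with $Y\in z^{-1}\mathbb Z[[1/z]]$. Since $\sqrt{1+4Y}\in\mathbb Z[[Y]]$, we get
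$$\sqrt{P_4/P_2}\in\mathbb Z[[1/z]].$$
This function extends holomorphically to the simply connected domain $\widehat{\mathbb C}\setminus K$.

The polynomial $P_2$ is irreducible, and $P_4$ is a power of the minimal polynomial of $\alpha^4$. They are coprime, because $\alpha^2$ and $\alpha^4$ have different houses. So $P_4/P_2$ has simple poles, and its square root is not rational. Pólya's theorem gives $\operatorname{cap}K\ge1$. ∎

### Proof of Theorem 1

Put $c=0.423$. Suppose that $\alpha$ is reciprocal with $\operatorname{house}(\alpha)\le e^{c/n}$, and take $n$ minimal. If $\alpha^2$ had degree $n/2$, it would be a reciprocal counterexample of smaller degree. So $\alpha^2$ has degree $n$, and Lemma 5 applies.

Let $\sigma$ be the number of conjugates outside the unit circle. The set of conjugates is invariant under $z\mapsto1/\bar z$. Hence $\sigma$ conjugates lie inside the circle, each on the same ray as a conjugate outside it. Their spines are contained in longer spines and can be omitted. Thus $K=\bigcup_{j=1}^N[0,\omega_j]$ with $N=2n-2\sigma$. The numbers $h_j=n\log|\omega_j|$ fall into three groups:

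- $\sigma$ of them are at most $4c$;
- another $\sigma$ are at most $2c$;
- the remaining $2(n-2\sigma)$ are zero.

Apply Theorem 4 and put $y_j=n\mu_j$, so that $y_j\ge0$ and $\sum y_j=n$. With $t=N/n\in[1,2]$, we obtain
$$0\le n\log\operatorname{cap}K\le\frac1n\sum_j(h_jy_j-\kappa y_j^2)-\frac{\log4-\kappa}t.\tag{11}$$

Take $\Lambda=0.18$. For $y\ge0$ and real $h$,
$$hy-\kappa y^2\le\Lambda y+\frac{\max(h-\Lambda,0)^2}{4\kappa}.$$
Since $\sigma/n=(2-t)/2$, inequality (11) gives
$$0\le\Lambda+(2-t)\,\frac{(4c-\Lambda)^2+(2c-\Lambda)^2}{8\kappa}-\frac{\log4-\kappa}t.$$
Here
$$\frac{(4c-\Lambda)^2+(2c-\Lambda)^2}{8\kappa}=\frac{1.512^2+0.666^2}{3.84}<0.711,\qquad\log4-\kappa>0.906.$$
By the inequality of arithmetic and geometric means,
$$0\le1.602-\Big(0.711\,t+\frac{0.906}t\Big)\le1.602-2\sqrt{0.711\cdot0.906}<1.602-1.605<0.$$
This contradiction proves Theorem 1. ∎

### Proof of Corollary 2

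Let $n=3k$. The polynomial $x^{3k}+x^{2k}-1$ has $2k$ roots of modulus $\theta^{1/(2k)}$ and $k$ roots of modulus $\theta^{-1/k}$. So its Mahler measure is $\theta$, and all its irreducible factors are nonreciprocal. By Smyth's theorem each factor has Mahler measure at least $\theta$. Hence the polynomial is irreducible.

Its roots therefore have degree $n$ and house $\theta^{3/(2n)}$. By Theorem 1, every reciprocal $\alpha$ of degree $n$ has strictly larger house. ∎

## 4. Nonreciprocal algebraic integers

If $\alpha$ is not a unit, then $\operatorname{house}(\alpha)^n\ge|P(0)|\ge2>e^{0.39}$. In view of Theorem 1, it remains to prove Theorem 3 for nonreciprocal units.

Let $\alpha$ be such a unit. Then $\alpha_i\bar\alpha_j\ne1$ for all $i,j$. In particular, no conjugate lies on the unit circle. Let $\nu\ge1$ be the number of conjugates outside the circle, and write $M=M(\alpha)$. Since $M\le\operatorname{house}(\alpha)^\nu$, Theorem 3 follows from the next statement.

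**Proposition 6.** *For a nonreciprocal unit, $\log M>0.39\,\nu/n$.*

For a power series $f=\sum_{k\ge0}f_kz^k$, let $T(f)=(f_{i-j})_{0\le i,j<n}$, where $f_k=0$ for $k<0$. These lower triangular Toeplitz matrices satisfy $T(fg)=T(f)T(g)$. Put
$$F(z)=\frac{P(z)}{z^nP(1/z)}\in\mathbb Z[[z]],\qquad A=T(F)T(F)^*.$$
Since $F(0)=\pm1$, the matrix $A$ is a positive definite integer matrix of determinant $1$. Let $x_1,\dots,x_n$ be its eigenvalues.

**Lemma 7.** *No $x_i$ equals $1$, exactly $\nu$ of them exceed $1$, and*
$$\prod_{x_i>1}x_i\le M^{2n}.$$

*Proof.* We have $F=g/h$, where
$$g(z)=\prod_{|\alpha_i|<1}\frac{z-\alpha_i}{1-\bar\alpha_iz},\qquad h(z)=\prod_{|\alpha_i|>1}\frac{1-\bar\alpha_iz}{z-\alpha_i}.$$
These are Blaschke products of degrees $n-\nu$ and $\nu$, and $|h(0)|=1/M$.

Let $f$ be a finite Blaschke product with zeros $c_1,\dots,c_m$. Telescoping gives
$$\frac{1-f(z)\overline{f(w)}}{1-z\bar w}=\sum_{j=1}^me_j^f(z)\overline{e_j^f(w)},\qquad e_j^f(z)=\frac{\sqrt{1-|c_j|^2}}{1-\bar c_jz}\prod_{i<j}\frac{z-c_i}{1-\bar c_iz}.$$
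Let $\mathbf e_j^f\in\mathbb C^n$ be the column of the first $n$ Taylor coefficients of $e_j^f$. Comparing coefficients gives
$$I-T(f)T(f)^*=\sum_j\mathbf e_j^f(\mathbf e_j^f)^*\ge0.\tag{12}$$
Consequently,
$$T(h)(I-A)T(h)^*=\sum_{j=1}^{n-\nu}\mathbf e_j^g(\mathbf e_j^g)^*-\sum_{j=1}^\nu\mathbf e_j^h(\mathbf e_j^h)^*.\tag{13}$$

The $n$ poles of $g$ and $h$ are distinct, because $\alpha$ is nonreciprocal. Each function in the list $e_1^g,\dots,e_{n-\nu}^g,e_1^h,\dots,e_\nu^h$ has a pole that the earlier ones lack. So these functions are linearly independent.

They vanish at infinity and have a common denominator of degree $n$ that is nonzero at $0$. A nontrivial linear combination therefore has a nonzero numerator of degree less than $n$, and cannot vanish to order $n$ at $0$. Thus the $n$ vectors in (13) form a basis of $\mathbb C^n$. By Sylvester's law of inertia, $I-A$ has $n-\nu$ positive and $\nu$ negative eigenvalues.

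Finally, put $A'=T(h)^{-1}(T(h)^{-1})^*$. Applying (12) to $g$ gives $A\le A'$, and applying it to $h$ gives $I\le A'$. Order the eigenvalues $x_i$ of $A$ and $x_i'$ of $A'$ increasingly. The min–max principle gives $\max(1,x_i)\le x_i'$. Hence
$$\prod_{x_i>1}x_i\le\det A'=|h(0)|^{-2n}=M^{2n}.\qquad∎$$

**Lemma 8.** *Let $a=0.0253$, $b=0.41485$, $d=0.145$, and*
$$\Phi(x)=a\log x+b\log|x-1|+d\log|x-2|.$$
*Then $\Phi(x)<0$ for $0<x<1$, and $\Phi(x)<\log x-0.78$ for $x>1$, $x\ne2$.*

*Proof.* On $(0,1)$ the function $\Phi$ is concave. Direct evaluation gives
$$\Phi'(0.04)>0,\qquad-0.006<\Phi'(0.05)<0,\qquad\Phi(0.05)<-0.0002.$$
So the maximum is attained in $[0.04,0.05]$. The tangent line at $0.05$ shows that it is less than $-0.0002+0.01\cdot0.006<0$.

For $x>1$ put $u=(x-2)^2/(x-1)$, so that $u+4=x^2/(x-1)$. Since $a+2b+d=1$,
$$\log x-\Phi(x)=\Big(b+\frac d2\Big)\log(u+4)-\frac d2\log u.$$
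The right side attains its minimum over $u>0$ at $u=2d/b=0.69904\ldots$. Its value there is $0.78006\ldots>0.78$. ∎

### Proof of Proposition 6

We have $\det A=1$. The integer $\det(A-I)$ is nonzero by Lemma 7. The integer $\det(A-2I)$ is congruent to $\det A$ modulo $2$, so it is also nonzero. Therefore
$$\sum_i\Phi(x_i)=b\log|\det(A-I)|+d\log|\det(A-2I)|\ge0.$$
On the other hand, Lemmas 7 and 8 give
$$\sum_i\Phi(x_i)<\sum_{x_i>1}(\log x_i-0.78)\le2n\log M-0.78\,\nu.$$
Hence $\log M>0.39\,\nu/n$. This proves Proposition 6 and completes the proof of Theorem 3. ∎
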